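\documentclass[12pt,notitlepage]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=1.0in]{geometry}

\newcommand{\mz}{\mathbb Z}
\newcommand{\mr}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fu}{\mathfrak u}
\newcommand{\eps}{\varepsilon}
\newcommand{\thalf}{\tfrac12}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{mytheo}{Theorem}[section]
\newtheorem{myprop}[mytheo]{Proposition}
\newtheorem{mycoro}[mytheo]{Corollary}
\newtheorem{mylemma}[mytheo]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We evaluate the $L^2$ mass of the Eisenstein series $E(z,1/2+iT)$ on a geodesic segment with an error term $O(T^{-\delta})$. The result is unconditional, and is uniform over all geodesic segments in a compact part of the upper half plane. For vertical geodesics, Young obtained the leading term with an error $O((\log T)^{35/36+\eps})$.

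The main tool is a power-saving bound for twisted averages along unipotent orbits in $Sp_4(\mr)/Sp_4(\mz)$, which requires no Diophantine condition.
\end{abstract}
\title[Eisenstein series on arbitrary geodesic segments]{A power saving for Eisenstein series on arbitrary geodesic segments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\subsection{Background and previous results}
Let $E(z,s)$ be the Eisenstein series for $SL_2(\mz)$, and put $E_T(z)=E(z,1/2+iT)$. Luo and Sarnak \cite{LS} proved that the mean of $|E_T|^2$ over a fixed disc is asymptotic to $\frac3\pi\log(1/4+T^2)$. This is the Eisenstein case of quantum unique ergodicity. Much less is known about the mass of an eigenfunction on a curve. There are restriction theorems for density one subsequences \cite{TZ,DZ}, and bounds for individual Maass forms on special curves \cite{GRS}. On the Lindel\"of hypothesis, Sun and Zhang \cite{SZ} obtain an asymptotic for Maass forms on the imaginary axis. Humphries \cite{Hu} has presented an approach through periods for closed geodesics and rational vertical ones.

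The results closest to ours are due to Young. In \cite{Y1} he evaluated the mass of $E_T$ on segments of the imaginary axis, with a power saving. In \cite{Y2} he treated every vertical geodesic. Fix $\delta_*>0$, let $T^{\delta_*}\ll Q\ll T^{1/3-\delta_*}$, and write
\begin{equation}\label{eq:Dirichlet}
2x=\frac aq+\vartheta,\qquad (a,q)=1,\quad 1\le q\le Q,\quad |q\vartheta|\le Q^{-1}.
\end{equation}
For $\psi$ the square of a real function in $C_c^\infty(0,\infty)$, \cite[Theorem 1.1]{Y2} states that
\begin{multline}\label{eq:Young}
\int_0^\infty\psi(y)|E_T(x+iy)|^2\frac{dy}y\\
=\frac3\pi\log(\tfrac14+T^2)\int_0^\infty\psi(y)\Big[1+B_q(1,T)J_0\Big(\frac{\vartheta T}y\Big)\Big]\frac{dy}y+O((\log T)^{\frac{35}{36}+\eps})
\end{multline}
uniformly in $x$, where $B_q(1,T)$ is the finite Euler product recalled in \eqref{eq:Bq} below. The saving is a small power of $\log T$, because the off-diagonal terms in the bulk range are bounded in absolute value by a sieve. We find cancellation in these terms. This gives a power saving, and the argument applies to every geodesic.

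\subsection{The main asymptotic result}
Fix a real $\psi\in C_c^\infty(0,\infty)$ and a compact set $\mathcal K\subset SL_2(\mr)$. For $g\in\mathcal K$ we parametrize a geodesic by $z=g(iy)$, and write
\[
\langle f\rangle=\int_0^\infty\psi(y)f(g(iy))\frac{dy}y .
\]
Let $\Lambda=\mz^2g$. For $v=(v',v'')\in\mr^2$ put $Q_y(v)=v'^2y+v''^2/y$ and $\sigma v=(v',-v'')$. A cusp $\fa=-d/c$ corresponds to the primitive vectors $\pm v_\fa=\pm(c,d)g$ of $\Lambda$, and we set
\[
|\fa|=|v_\fa|,\qquad y_\fa=\frac{\im z}{|cz+d|^2}=\frac1{Q_y(v_\fa)} .
\]
Let $\theta(s)=\pi^{-s}\Gamma(s)\zeta(2s)$, $\mu=\theta(\thalf+iT)/|\theta(\thalf+iT)|$, $\tau_{iT}(n)=\sum_{ab=n}(a/b)^{iT}$, and
\begin{equation}\label{eq:LT}
\mathcal L_T=2\re\frac{\theta'}\theta(\thalf+iT)=\log(\tfrac14+T^2)+4\re\frac{\zeta'}\zeta(1+2iT)-2\log\pi+O(T^{-1}).
\end{equation}

The main term depends on rational approximations to $\sigma$. Let $Y=T^\eta$ with $\eta>0$ small. We call a primitive $M\in\End(\Lambda)$ \emph{resonant} if
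\[
\|M\|\le Y,\qquad \dist(M,\mr\sigma)\le Y/T
\]
in the Frobenius norm. For large $T$, integrality shows that such an $M$ is unique up to sign, and that $\tr M=0$ and $\det M=-\Delta$ with $\Delta\geq1$. It acts as an involution on the cusps. On the upper half plane it acts as the reflection $z\mapsto z^*$ in a geodesic which is closed or joins two cusps. With the convention $\tau_{iT}(p^{-1})=0$, put
\begin{equation}\label{eq:b}
b_\Delta(T)=\Delta^{-1/2}\prod_{p^k\|\Delta}\frac{p\,\tau_{iT}(p^k)-\tau_{iT}(p^{k-2})}{p+1}.
\end{equation}
The set $\mathcal P$ of \emph{resonant pairs} consists of all $(\fa,\fa)$, all $(\fa,M\fa)$ if $M$ exists, and all $(\fa,\fb)$ with $|\fa|,|\fb|\le Y$. We shall see that
\[
\mathcal Z(w)=\sum_{(\fa,\fb)\in\mathcal P}\big\langle y_\fa^{1/2+iT+w}y_\fb^{1/2-iT+w}\big\rangle
\]
continues to $\re w\ge-1/5$, with at most a simple pole at $w=0$. Let $\mathcal Z_0$ be the constant term of its Laurent expansion there, and set
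\begin{equation}\label{eq:C}
\mathcal C=2\mathcal Z_0+2\re\Big\langle\Big(\mu\sum_{|\fa|\le Y}y_\fa^{1/2+iT}\Big)^2\Big\rangle .
\end{equation}

\begin{mytheo}\label{thm:main}
For each sufficiently small $\eta>0$ there is $\delta=\delta(\eta)>0$ such that, as $T\to\infty$,
\[
\langle|E_T|^2\rangle=\frac3\pi\mathcal L_T\,\big\langle1+b_\Delta(T)J_0\big(T\,d(z,z^*)\big)\big\rangle+\mathcal C+O(T^{-\delta}),
\]
and $\mathcal C\ll1$. Here $d$ is the hyperbolic distance, and the term with $b_\Delta(T)$ is omitted if there is no resonant matrix. Both estimates are uniform in $g\in\mathcal K$.
\end{mytheo}

For vertical geodesics this sharpens \eqref{eq:Young} as follows.

\begin{mycoro}\label{coro:vertical}
Assume \eqref{eq:Dirichlet}, take $\eta\le\delta_*/2$ small, and define $\mathcal C$ using $g=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$. Then, uniformly for $0\le x\le1$,
\[
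\int_0^\infty\psi(y)|E_T(x+iy)|^2\frac{dy}y=\frac3\pi\mathcal L_T\int_0^\infty\psi(y)\Big[1+B_q(1,T)J_0\Big(\frac{\vartheta T}y\Big)\Big]\frac{dy}y+\mathcal C+O(T^{-\delta}).
\]
\end{mycoro}

Thus the error in \eqref{eq:Young} equals $\frac{12}\pi\re\frac{\zeta'}\zeta(1+2iT)$ times the integral in its main term, plus $O(1)$. In particular it is $O((\log T)^{2/3+\eps})$, by \cite[Theorem 8.29]{IK}.

For most geodesics $\mathcal C$ has a simple shape. Let $k(z)=\lim_{s\to1}\big(E(z,s)-\frac3{\pi(s-1)}\big)$ be the function in Kronecker's limit formula, and let $\wedge$ denote the determinant on $\mr^2$.

\begin{mycoro}\label{coro:generic}
Fix $g$, and suppose that $|v_\fa\wedge\sigma v_\fb|\gg(|\fa||\fb|)^{-A}$ for some $A$ and all $\fa\ne\fb$. Then for some $\delta=\delta(A)>0$,
\[
\langle|E_T|^2\rangle=\Big\langle\frac3\pi\mathcal L_T+2k(z)\Big\rangle+O(T^{-\delta}).
\]
The hypothesis holds for almost every $g$, and for the vertical geodesic above any irrational $x$ which is not a Liouville number.
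\end{mycoro}

We have not computed $\delta$. The proof would give a very small value, and we do not improve the exponent of \cite{Y1} at $x=0$. The method does not apply to cusp forms.

\subsection{Overview}
We treat $E(z,s)$ as an Epstein zeta function, as Blomer \cite{Bl} did for the sup-norm problem. An approximate functional equation writes $2|\zeta(1+2iT)|^2\langle|E_T|^2\rangle$ as a sum over $v_1,v_2\in\Lambda$ with $|v_1||v_2|\le T^{1+\eps}$. The $y$-integral forces $v_1$ to be nearly parallel to $v_2$ or to $\sigma v_2$, and leaves the oscillating factor $(|v_2|/|v_1|)^{2iT}$. The resonant pairs, together with one range that we dualize, give the main terms (Section \ref{section:main}).

The rest is split into blocks $\mathcal S=\mathcal S(X_1,X_2,\kappa)$, defined in \eqref{eq:block}. In a block, $|v_i|\asymp X_i$ with $X_1\ge X_2$, and $\kappa$ measures the angle from $v_2$ to the nearest coordinate axis. For each $v_2$, the vector $v_1$ runs over a region of area about $J=X_1^2/(T\kappa)$. Let $P=T^\beta$, where $\beta/\eta$ is a sufficiently small absolute constant.

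\begin{myprop}\label{prop:large}
If $J\ge P$, then $\mathcal S\ll T^{-\delta}$.
\end{myprop}
\begin{myprop}\label{prop:short}
If $J<P$ and $X_1X_2\le T/P$, then $\mathcal S\ll T^{-\delta}$.
\end{myprop}
\begin{myprop}\label{prop:bulk}
If $J<P$ and $X_1X_2>T/P$, then $\mathcal S\ll T^{-\delta}$.
\end{myprop}

We prove the first by van der Corput's method in Section \ref{section:large}, and the second by counting in Section \ref{section:short}. The third is the main difficulty. It asks for cancellation over the small values of an arbitrary form $v_1\wedge\sigma v_2$ of signature $(2,2)$. In Section \ref{section:bulk} we convert this sum to a twisted average along a unipotent orbit in $Sp_4(\mr)/Sp_4(\mz)$. We control the cusp by counting rational planes, following Eskin, Margulis and Mozes \cite{EMM}.

The twisted average is bounded in Section \ref{section:dynamics}. For horocycle flows such bounds are due to Venkatesh \cite{Ve}, who deduces them from effective equidistribution. Polynomial equidistribution has been proved in a number of higher rank cases, for example in \cite{LMW,Lin,LMY}, but we do not need to know where our orbit equidistributes. We use the shearing of nearby orbits, due to Ratner \cite{Ra} and made effective for closed orbits in \cite{EMV}. We combine it with a comparison of stable and unstable dimensions, in the spirit of Margulis and Tomanov \cite{MT}. A pigeonhole argument over scales, of the kind used in \cite{Tao,GMSY}, replaces the ergodic theorem.

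\section{Notation and initial developments}
\subsection{Notation}
The letters $C,c$ denote positive constants, absolute unless stated otherwise, while $\delta>0$ may depend on $\eta$. All three may change from line to line, as may the arbitrarily small $\eps$. Implied constants may depend on $\psi,\mathcal K,\eta,\eps$. We always take $T$ large, and call $O(T^{-100})$ \emph{negligible}. We use $\zeta(1+2iT)^{\pm1}\ll T^\eps$ without comment. For $v\ne0$ with polar angle $\phi$, put
\[
\kappa(v)=\max(|\sin2\phi|,T^{-1/2}).
\]
We apply terms defined for cusps to all nonzero vectors of $\Lambda$ on the corresponding lines, and conversely.

\subsection{Miscellaneous lemmas}
Distinct cusps satisfy $|v_\fa\wedge v_\fb|\ge1$. Hence, for any arc of length $\phi$,
\begin{equation}\label{eq:count}
\#\{\fa:|\fa|\le X,\ \text{the direction of $v_\fa$ lies in the arc}\}\ll1+X^2\phi .
\end{equation}
We also use Blichfeldt's bound. If the points of a lattice in a convex body containing $0$ span a subspace $V$, then their number is $\ll$ the volume of the section by $V$, divided by the covolume of the lattice in $V$.

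\begin{mylemma}\label{lemma:vdC}
For each $\lambda>0$ there is $0<c(\lambda)<1/10$ with the following property. Let $u,v\in\mr^2$ satisfy $T^{-2}\le\rho:=|u|/|v|\le T^{-\lambda}$, and suppose that the lines they span make an angle at most $T^{-\lambda}$. Then
\[
\sum_{1\le j\le\ell}|v+ju|^{-2iT}\ll\rho^{-4/5}T^{-c(\lambda)}\qquad(\ell\ll\rho^{-4/5}).
\]
In particular, $\sum_{D<d\le D'}d^{-2iT}\ll DT^{-c(\lambda)}$ for $T^\lambda\le D\le D'\le2D\le T^2$.
\end{mylemma}
\begin{proof}
Choose $2\le k\ll1/\lambda$ with $\rho^{3/2}\le T\rho^k\le\rho^{1/2}$. View $u,v$ as complex numbers. The $k$-th derivative of the phase is a constant multiple of $T\re\big((u/(v+ju))^k\big)$, which has size $T\rho^k$. By van der Corput's test \cite[Theorem 5.13]{Ti}, the sum is
\[
\ll\ell(T\rho^k)^{1/(2^k-2)}+\ell^{1-4/2^k}(T\rho^k)^{-1/(2^k-2)}.
\]
This suffices, since $\frac45\cdot\frac4{2^k}>\frac32\cdot\frac1{2^k-2}$ for $k\ge2$.
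\end{proof}

\subsection{Initial developments}
The function
\[
\mathcal E(z,s)=\theta(s)E(z,s)=\thalf\pi^{-s}\Gamma(s)\sum_{0\ne v\in\Lambda}Q_y(v)^{-s}
\]
is invariant under $s\mapsto1-s$ and has poles only at $0$ and $1$. Thus $\mathcal E(z,\thalf+iT+w)\mathcal E(z,\thalf-iT+w)$ is even in $w$, and up to a negligible error
\begin{equation}\label{eq:AFE}
\langle|E_T|^2\rangle=\frac2{2\pi i}\int_{(1)}\frac{\langle\mathcal E(z,\frac12+iT+w)\mathcal E(z,\frac12-iT+w)\rangle}{|\theta(\frac12+iT)|^2}e^{w^2}\frac{dw}w
=\sum_{v_1,v_2\ne0}\frac{\Phi(v_1,v_2)}{2|\zeta(1+2iT)|^2}.
\end{equation}
Here
\begin{gather}
\Phi(v_1,v_2)=\big\langle Q_y(v_1)^{-1/2-iT}Q_y(v_2)^{-1/2+iT}V(Q_y(v_1)Q_y(v_2))\big\rangle,\label{eq:Phi}\\
V(x)=\frac1{2\pi i}\int_{(1)}(\pi^2x)^{-w}\frac{\Gamma(\frac12+iT+w)\Gamma(\frac12-iT+w)}{|\Gamma(\frac12+iT)|^2}e^{w^2}\frac{dw}w .\notag
\end{gather}
Stirling's formula gives $x^jV^{(j)}(x)\ll_{j,A}(1+x/T^2)^{-A}$.

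\begin{mylemma}\label{lemma:Omega}
Let $v_i$ have polar coordinates $(r_i,\phi_i)$, and put $t=\cos2\phi_1$ and
\begin{equation}\label{eq:h}
h=T(\cos2\phi_2-\cos2\phi_1),\qquad\text{so that}\quad|h|=2T\frac{|v_1\wedge v_2|\,|v_1\wedge\sigma v_2|}{r_1^2r_2^2}.
\end{equation}
Then $\Phi(v_1,v_2)=r_1^{-1-2iT}r_2^{-1+2iT}\Omega(r_1,r_2,t,h)$, where $\Omega$ and all its derivatives by $r_1\partial_{r_1}$, $r_2\partial_{r_2}$, $\partial_t$, $\partial_h$ are $\ll_A(1+|h|)^{-A}(1+r_1r_2/T)^{-A}$.
\end{mylemma}
\begin{proof}
With $y=e^x$ we have $Q_y(v_1)=r_1^2f(t,x)$, where $f(t,x)=\cosh x+t\sinh x\asymp1$. The phase in $\Omega$ is
\[
T\log\frac{f(t+h/T,x)}{f(t,x)}=h\int_0^1\frac{\sinh x}{f(t+uh/T,x)}\,du .
\]
The last integral has bounded derivatives in $t,h,x$, and its $x$-derivative is $\int_0^1f^{-2}du\asymp1$. Now integrate by parts in $x$.
\end{proof}

We may therefore smoothly restrict to $|h|\le T^\eps$ and $r_1r_2\le T^{1+\eps}$. Since $|\sin2\phi_2|\le|\sin(\phi_1+\phi_2)|+|\sin(\phi_1-\phi_2)|$, the first condition implies
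\begin{equation}\label{eq:window}
\phi_1\equiv\pm\phi_2+O\Big(\frac{T^\eps}{T\kappa(v_2)}\Big)\pmod\pi,\qquad\kappa(v_1)\ll T^\eps\kappa(v_2).
\end{equation}

Call $\fb$ \emph{glancing} if $|\fb|^2\kappa(\fb)\le1$. Then $|\fb|\le T^{1/4}$, and by \eqref{eq:count} each dyadic range of $|\fb|$ contains $O(1)$ glancing cusps. Put
\[
\nu=\thalf c(\beta/30),\qquad N_\fb=\min\big(T^{1+\nu}\kappa(\fb),T^{11/20}\big)^2 .
\]
Fix a smooth $U$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If $v_2$ lies on a glancing cusp $\fb$, define $\Phi^\sharp(v_1,v_2)$ by inserting $1-U(Q_y(v_1)/N_\fb)$ in \eqref{eq:Phi}. Otherwise put $\Phi^\sharp=0$. Lemma \ref{lemma:Omega} holds for $\Phi^\sharp$ too, with $\fb$ fixed. Writing $\Phi^\flat(v_1,v_2)=\Phi(v_1,v_2)-\Phi^\sharp(v_1,v_2)-\overline{\Phi^\sharp(v_2,v_1)}$, we have
\begin{equation}\label{eq:split}
\sum_{v_1,v_2}\Phi=\sum_{\mathcal P}\Phi+2\re\sum_{\text{not }\mathcal P}\Phi^\sharp+\sum_{\text{not }\mathcal P}\Phi^\flat .
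\end{equation}
A smooth dyadic partition of unity splits the last sum into $O(\log^3T)$ blocks
\begin{equation}\label{eq:block}
\mathcal S=\sum_{(v_1,v_2)\notin\mathcal P}\Phi^\flat(v_1,v_2)\,w_0\Big(\frac{|v_1|}{X_1}\Big)w_0\Big(\frac{|v_2|}{X_2}\Big)w_0\Big(\frac{\kappa(v_2)}\kappa\Big).
\end{equation}
By conjugate symmetry, used before the partition in $\kappa$, we may assume $X_1\ge X_2$. Then $X_2\ll T^{1/2+\eps}$, so $\Phi^\sharp(v_2,v_1)=0$. In a block we write $\omega=1/(T\kappa)$, so that $J=X_1^2\omega$.

Theorem \ref{thm:main} follows from \eqref{eq:AFE}, \eqref{eq:split}, Propositions \ref{prop:large}--\ref{prop:bulk}, and the results of the next section.

\section{The resonant pairs: extracting the main term}\label{section:main}
\subsection{The series attached to a reflection}
We need the following observation. The map $M\mapsto v_\fa\wedge Mv_\fb$ is an integral linear form of size $\ll|\fa||\fb|$ on the rank three lattice of traceless elements of $\End(\Lambda)$. It corresponds to the symmetric product $v_\fa v_\fb$, so distinct unordered pairs give independent forms. Taking a cross product, we see that
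\begin{equation}\label{eq:rigid}
\begin{gathered}
\text{for distinct pairs $\{\fa,\fb\}$ and $\{\fa',\fb'\}$, the common kernel of these forms}\\
\text{is generated by one matrix, of norm $\ll|\fa||\fb||\fa'||\fb'|$.}
\end{gathered}
\end{equation}

\begin{mylemma}\label{lemma:ZM}
Let $M\in\End(\Lambda)$ be primitive and traceless with $\det M=-\Delta<0$. Put $\sigma_M=M/\sqrt\Delta$, assume $\|\sigma_M-\sigma\|\le T^{-1/4}$, and let $K=1+T\|\sigma_M-\sigma\|$. Then for $X\ge2$,
\begin{equation}\label{eq:ZMabs}
\sum_{|\fa|\le X}\big|\langle y_\fa^{1/2+iT}y_{M\fa}^{1/2-iT}\rangle\big|\ll1+(\Delta K)^{-1/8}\log X .
\end{equation}
The series $\mathcal Z_M(w)=\sum_\fa\langle y_\fa^{1/2+iT+w}y_{M\fa}^{1/2-iT+w}\rangle$ continues to $\re w\ge-1/5$, with at most a simple pole at $0$. Away from the pole it is $\ll(\Delta K(1+|w|))^C$ for $\re w\le1$. Its constant term at $0$ is $O(1)$, and its residue is
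\[
\frac3{2\pi}b_\Delta(T)\big\langle P_{-1/2+iT}(\cosh d(z,z^*))\big\rangle .
\]
\end{mylemma}
\begin{proof}
Write $Mv_\fa=\pm e_\fa v_{M\fa}$ with $e_\fa\ge1$. The elementary divisors of $M$ are $1$ and $\Delta$. So, in a suitable basis of $\Lambda$, $e_\fa$ is the greatest common divisor of $\Delta$ and the first coordinate of $v_\fa$. With $\mathbf e=(\cos\phi,\sin\phi)$, we have
\begin{gather*}
\mathcal Z_M(w)=\sum_\fa(e_\fa^2/\Delta)^{1/2-iT+w}|\fa|^{-2-4w}A_w(\phi_\fa),\\
A_w(\phi)=\big\langle Q_y(\mathbf e)^{-1/2-iT-w}Q_y(\sigma_M\mathbf e)^{-1/2+iT-w}\big\rangle .
\end{gather*}
Clearly $A_w\ll1$ and $A_w'\ll K+|w|$. For $|w|\le1/10$, the proof of Lemma \ref{lemma:Omega} gives
\[
A_w(\phi)\ll\big(1+T|\mathbf e\wedge\sigma_M\mathbf e|\,|\mathbf e\wedge\sigma\sigma_M\mathbf e|\big)^{-1}.
\]
The two quadratic forms in $\mathbf e$ have norms $\asymp1$ and $\asymp\|\sigma_M-\sigma\|$. Hence $A_w\ll K^{-1/2}$ outside $O(1)$ arcs of length $O(K^{-1/8})$.

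The summand in \eqref{eq:ZMabs} is $\asymp|A_0(\phi_\fa)|/(|\fa||M\fa|)$. By \eqref{eq:rigid}, at most two cusps have $|\fa||M\fa|\le c\Delta^{1/4}$, where $c$ depends on $\mathcal K$. Consider next the cusps with $e_\fa=e$ and $|\fa||M\fa|\le B$. They have $|\fa|^2\ll Be/\sqrt\Delta$, and their mutual determinants are divisible by $e$. So an arc of length $\phi$ contains $\ll1+\phi B/\sqrt\Delta$ of them. Summing over $e\mid\Delta$ and over dyadic $\Delta^{1/4}\ll B\ll\sqrt\Delta X^2$ gives \eqref{eq:ZMabs}.

Now count primitive vectors in sectors and in residue classes modulo $\Delta$, by M\"obius inversion, and apply partial summation. This shows that the terms of $\mathcal Z_M(w)$ with $|\fa|>X$ sum to
\begin{equation}\label{eq:tail}
\frac3{2\pi}\frac{X^{-4w}}w\,b(w)\,\mathcal A(w)+O\big((\Delta K(1+|w|))^CX^{-1/6}\big),
\end{equation}
with an error term holomorphic in $\re w\ge-1/5$. Here $\mathcal A(w)$ is the mean of $A_w$ over the circle, and $b(w)$ is the mean of $(e^2/\Delta)^{1/2-iT+w}$ over $\mathbb P^1(\mz/\Delta\mz)$. This gives the continuation and the growth bound.

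For $p^k\|\Delta$ and $1\le j\le k$, the probability that $p^j\mid e$ is $p^{1-j}/(p+1)$. It follows that $b(0)=b_\Delta(T)$, and that $b(w)\mathcal A(w)\ll(\Delta K)^{-1/8}$ for $|w|\le1/10$. Taking $X$ to be a large fixed power of $2\Delta K$ in \eqref{eq:ZMabs} and \eqref{eq:tail} bounds the constant term. Finally, $Q_y$ and $Q_y\circ\sigma_M$ are the quadratic forms attached to $z$ and $z^*$. A unimodular change of variables therefore turns the mean over $\phi$ at $w=0$ into
\begin{equation}\label{eq:Legendre}
\frac1{2\pi}\int_0^{2\pi}(\cosh d+\sinh d\cos\phi)^{-1/2+iT}d\phi=P_{-1/2+iT}(\cosh d),\qquad d=d(z,z^*).
\end{equation}
This gives the residue.
\end{proof}

\subsection{Evaluation of the residue}
The first sum on the right of \eqref{eq:split} contributes to $\langle|E_T|^2\rangle$ the amount
\[
\frac2{2\pi i}\int_{(1)}\Theta(w)\mathcal Z(w)e^{w^2}\frac{dw}w,\qquad\Theta(w)=\frac{\theta(\frac12+iT+w)\theta(\frac12-iT+w)}{|\theta(\frac12+iT)|^2}.
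\]
Apart from $O(Y^4)$ terms, $\mathcal Z(w)$ is $\langle E(z,1+2w)\rangle+\mathcal Z_M(w)$, where the second series is absent if there is no resonant $M$. Move the contour to $\re w=-1/5$. The poles at $\pm iT$ are negligible. Weyl's bound for $\zeta$ gives $\Theta(w)\ll T^{-2/15+\eps}$ on the new line when $|w|\le T^\eps$, so the new integral is $O(Y^CT^{-1/8})$.

We have $\Theta(0)=1$ and $\Theta'(0)=\mathcal L_T$, and $E(z,1+2w)$ has residue $3/(2\pi)$. Also \eqref{eq:Legendre} equals $J_0(Td)+O(Y^2/T)$, because $d\ll Y/T$. So the pole at $0$ gives
\[
\frac3\pi\mathcal L_T\big\langle1+b_\Delta(T)J_0(Td(z,z^*))\big\rangle+2\mathcal Z_0+O(T^{-1/2}).
\]

\subsection{The glancing cusps}
We show that the second sum on the right of \eqref{eq:split} gives the second term of \eqref{eq:C}, up to $O(T^{-\delta})$.

We may first restore the resonant pairs. Indeed, a glancing $\fb$ has $O(Y^2)$ resonant partners $\fa$, all with $|\fa|\le YT^{1/4}$. In $\Phi^\sharp$ we then have $v_1=\pm dv_\fa$ with $d\ge T^{1/5}$, and Lemma \ref{lemma:vdC} bounds these terms by $O(Y^2T^{-c})$.

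For each glancing $\fb$, the complete sum of $\Phi^\sharp/(2|\zeta(1+2iT)|^2)$ is the integral in \eqref{eq:AFE} with two changes. The second factor becomes $\theta(\frac12-iT+w)y_\fb^{1/2-iT+w}$. With $s=\frac12+iT+w$, the first factor becomes
\[
\mathcal E(z,s)-\thalf\pi^{-s}\Gamma(s)\sum_{v\neq0} Q_y(v)^{-s}U(Q_y(v)/N_\fb).
\]
Move to $\re w=\eps$ and truncate to $|w|\le T^\eps$. The Mellin transform $\widetilde U$ decays rapidly, and its only pole is at $0$, with residue $1$. By Mellin inversion and the functional equation, the first factor may be replaced by
\[
-\sum_\fa\frac1{2\pi i}\int_{(-2)}\frac{\pi^u\Gamma(s)}{\Gamma(s+u)}\theta(1-s-u)\,y_\fa^{1-s-u}N_\fb^u\,\widetilde U(u)\,du .
\]
Here and below, poles at height about $T$ are negligible. The gamma factors have size $|\Gamma(s)|T^{-2\re u+O(\eps)}$.

Moving left shows that the terms with $|\fa|>T^{1/2-\nu+\eps}$ are negligible. For $|\fa|\le Y$ we move to $\re u=1/4$. This gives $\theta(1-s)y_\fa^{1-s}+O(|\Gamma(s)|T^{-1/20})$, by Weyl's bound and $N_\fb\le T^{11/10}$. For the other $\fa$ we move to $\re u=-\eps$ and integrate over $y$ first. Since $(y\partial_y)^2\log Q_y(v)\asymp\sin^22\phi\ge0$, the second derivative test gives
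\begin{equation}\label{eq:convex}
\big\langle(y_\fa y_\fb)^{1/2-iT}\big\rangle\ll\frac{T^{-1/2}}{|\fa||\fb|\max(\kappa(\fa),\kappa(\fb))},
\end{equation}
and the shifts by $u$ and $w$ cost only $T^\eps$. By \eqref{eq:count}, these $\fa$ contribute $O(T^\eps(Y^{-1}+T^{-\nu}))$ in total.

The same bound lets us replace the sum over glancing $\fb$ by the sum over all $|\fb|\le Y$. The glancing $\fb$ with $|\fb|>Y$ contribute $O(T^\eps/Y)$. The other $\fb$ with $|\fb|\le Y$ have $\kappa(\fb)>Y^{-2}$, and contribute $O(Y^CT^{-1/2+\eps})$. We are left with
\[
\frac2{2\pi i}\int_{(\eps)}\frac{\theta(\frac12-iT-w)\theta(\frac12-iT+w)}{|\theta(\frac12+iT)|^2}\sum_{|\fa|,|\fb|\le Y}\big\langle y_\fa^{1/2-iT-w}y_\fb^{1/2-iT+w}\big\rangle e^{w^2}\frac{dw}w .
\]
The integrand is odd, so up to a negligible error this is the residue at $0$. That residue is $\langle(\overline\mu\sum_{|\fa|\le Y}y_\fa^{1/2-iT})^2\rangle$, as required.

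\subsection{Bounding $\mathcal C$}\label{section:C}
At most two cusps with $|\fa|\le Y$ have $\kappa(\fa)\le T^{-1/4}$. So the second term of \eqref{eq:C} is $O(1)$ by \eqref{eq:convex}. The pairs $(\fa,\fa)$ contribute $\langle k\rangle$ to $\mathcal Z_0$. The pairs $(\fa,M\fa)$ off the diagonal contribute $O(1)$ by Lemma \ref{lemma:ZM}, since $M$ fixes at most two cusps.

The remaining pairs have $\fa\ne\fb$ and $|\fa|,|\fb|\le Y$. By \eqref{eq:h} they are negligible unless $|v_\fa\wedge\sigma v_\fb|\le T^{-1/2}$. One such unordered pair contributes $O(1)$. If there are two, then \eqref{eq:rigid} gives a primitive traceless $M_1$ with $\|M_1\|\ll Y^4$ and $\dist(\sigma,\mr M_1)\ll Y^2T^{-1/2}$. By integrality, all such pairs have the form $(\fa,M_1\fa)$, and a resonant matrix can only be $\pm M_1$. If $M_1$ is resonant, these pairs were already counted. Otherwise its parameters in Lemma \ref{lemma:ZM} satisfy $\Delta K\gg Y$, and \eqref{eq:ZMabs} with $X=Y$ gives $O(1)$. Thus $\mathcal C\ll1$.

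\section{Large values of $J$ via exponential sums}\label{section:large}
In this section we prove Proposition \ref{prop:large}. We first claim that the $v_2$ occurring in the block satisfy
\begin{equation}\label{eq:trivial}
\sum_{v_2}\frac J{X_1X_2}\ll X_1\omega\sum_\fb\frac1{|\fb|}\ll T^{\nu+\eps}.
\end{equation}
By \eqref{eq:count}, the cusps which are not glancing contribute $\ll X_1\omega X_2\kappa\ll T^\eps$. A glancing cusp occurs only if $X_1^2\ll N_\fb$, and then $X_1\omega\ll T^\nu$. This proves the claim.

By \eqref{eq:window}, for given $v_2$ the vector $v_1$ lies in at most four disjoint sectors, which we call \emph{windows}. Each has angle $O(T^\eps\omega)$ and contains one of the directions $\pm v_2$, $\pm\sigma v_2$, which we call its centre.

\subsection{Single lines}
Suppose that for each $\fb$ we select $O(1)$ cusps $\fa$ whose lines meet its windows. We claim that these lines contribute $O(T^{-\delta})$ to $\mathcal S$. By Lemma \ref{lemma:vdC}, the sum over $v_1\in\mz v_\fa$ is
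\[
\ll(X_1X_2)^{-1}\big(J^{1/2}+T^{-2\nu}X_1/|\fa|\big).
\]
We may assume $4\nu\le\beta$. Then \eqref{eq:trivial} handles the first term, and also the second when $|\fa|\ge X_1/J$. What remains is $T^{-2\nu}\sum1/(|\fa||\fb|)$, over the selected pairs with $|\fa|<1/(X_1\omega)$. By \eqref{eq:count}, the number of these with $|\fa|\asymp A_1$ and $|\fb|\asymp A_2$ is
\[
\ll T^\eps\min\big(A_2^2,\ A_1^2(1+A_2^2\omega)\big)\ll T^\eps A_1A_2,
\]
because $A_1A_2\omega\ll1$. This proves the claim.

Each $\fb$ has $O(1)$ resonant partners meeting its windows, so we may restore the resonant pairs to $\mathcal S$. Enlarge each window, by a large constant factor in radius and angle, to a sector with vertex $0$. By the claim we may discard a window if the lattice points in its enlargement are collinear. By Blichfeldt's bound, each of the other enlargements contains $O(T^\eps J)$ lattice points.

\subsection{Shifting by a short vector}
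Fix a window. By Minkowski's theorem there is $0\ne u\in\Lambda$ such that
\[
\rho:=|u|/X_1\le J^{-1/20},\qquad\phi\ll J^{1/20}/(X_1|u|),
\]
where $\phi$ is the angle between the line $\mr u$ and the centre. As $J\ge1$, we have $X_1\gg T^{1/4}$ and $\phi\le T^{-1/5}$.

Suppose first that $\phi\le\omega\rho^{-1/5}$. Replace $v_1$ by $v_1+ju$ and average over $1\le j\le\rho^{-4/5}$. Along each progression that meets the support, the radius changes by $o(X_1)$ and the polar angle changes by $O(\omega)$. So the smooth weight has variation $O(T^\eps/(X_1X_2))$, by Lemma \ref{lemma:Omega} and \eqref{eq:window}. There are $O(T^\eps J)$ such progressions. By Lemma \ref{lemma:vdC} and partial summation, the window contributes $\ll T^{\eps-2\nu}J/(X_1X_2)$. This suffices by \eqref{eq:trivial}.

In the remaining windows we have $\omega\rho^{-1/5}\ll J^{1/20}/(X_1^2\rho)$, which means that
\[
|u|\ll B:=X_1J^{-19/16}.
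\]
For given $u$, the cusp $\fb$ lies in two arcs of length $\phi_u\asymp J^{1/20}/(X_1|u|)$. By \eqref{eq:count}, all but $O(1)$ of these cusps together contribute $O(X_2\phi_u)$ to $\sum1/|\fb|$. As $u$ varies there are $O(B^2)$ excepted cusps, and they contribute $O(B)$. Hence $\sum1/|\fb|\ll J^{1/20}B$, the sum being over the cusps that have such a window. Estimated trivially, these windows contribute
\[
\ll T^\eps\frac J{X_1}J^{1/20}B=T^\eps J^{-11/80}.
\]
This proves Proposition \ref{prop:large}.

\section{Small values of $X_1X_2$ via counting}\label{section:short}
Proposition \ref{prop:short} rests on the following rigidity statement.

\begin{mylemma}\label{lemma:rigid}
There is $c=c_\beta>0$ such that the following holds with $K=T^c$. Let $\Lambda_2\in\{\Lambda,\sigma\Lambda\}$ and $P\le X\ll T/P$. Let $\mathcal A$ be a set of at least $X/K$ pairs of primitive vectors $(p,q)\in\Lambda\times\Lambda_2$. Suppose that in each pair $|p|,|q|\in[\sqrt X/K,K\sqrt X]$, and the angle between $p$ and $q$ is at most $K/T$. Then there is $0\ne M\in\Hom(\Lambda,\Lambda_2)$ with $\|M\|\le P$ and $\dist(M,\mr I)\le P/T$, such that $Mp\in\mr q$ for some $(p,q)\in\mathcal A$.
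\end{mylemma}
\begin{proof}
Write $A\lesssim B$ for $|A|\le K^{O_\beta(1)}B$, and put $\lambda=X/T$. To each pair attach $s=|q|/|p|$. Then $q-sp\lesssim\sqrt X/T$, so any two pairs satisfy
\begin{equation}\label{eq:ss}
q\wedge q'-ss'\,p\wedge p'\lesssim\lambda .
\end{equation}
Distinct primitive vectors of this size make an angle $\gtrsim1/X$. In particular $p$ determines $q$.

Let $\mathcal A'\subset\mathcal A$ have $\gtrsim X$ elements, and let $D\le X$ exceed a suitable power of $K$. Then at least half the elements of $\mathcal A'$ belong to a \emph{$D$-triple} in $\mathcal A'$, meaning three pairs whose mutual determinants satisfy $D\lesssim|p\wedge p'|\lesssim D$. To see this, cut the circle into equal arcs of length $\asymp D/X$ and at most $1$. Discard the arcs containing less than half the average number of directions $p$. Each remaining arc contains $\gtrsim D$ directions, spaced $\gtrsim1/X$ apart, and the claim follows.

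Apply this first with $D\lesssim1$. In a triple, \eqref{eq:ss} and the identity $s^2=(ss')(ss'')/(s's'')$ show that $s^2-r\lesssim\lambda$ for a positive rational $r$ of height $\lesssim1$. By the pigeonhole principle, one value of $r$ serves for a set $\mathcal A_0$ of $\gtrsim X$ pairs.

Let $D_j=\min(X,P^{j/2})$. We construct sets $\mathcal A_j$ of $\gtrsim X$ pairs on which $s^2-r\lesssim\lambda/D_j$. Suppose that two pairs of $\mathcal A_j$ have $p\wedge p'\lesssim D_{j+1}$. Then $q\wedge q'-r\,p\wedge p'\lesssim P^{-1/2}$ by \eqref{eq:ss}. This number is rational with denominator $\lesssim1$, so
\begin{equation}\label{eq:isotropic}
q\wedge q'=r\,p\wedge p' .
\end{equation}
Inserting this in \eqref{eq:ss} gives $ss'-r\lesssim\lambda/D_{j+1}$ within every $D_{j+1}$-triple. Hence $s^2-r\lesssim\lambda/D_{j+1}$ for every member of such a triple. This defines $\mathcal A_{j+1}$.

After $O(1/\beta)$ steps we reach $D_j=X$. Now $s-\sqrt r\lesssim1/T$, and \eqref{eq:isotropic} holds for any two pairs of $\mathcal A_j$. So $\mathcal A_j$ spans an isotropic subspace for a symplectic form on $\mr^4$. This subspace has dimension at most two, and is therefore the graph $q=Sp$ of a linear map. Using two pairs with $|p\wedge p'|\gtrsim X$, we find $S-\sqrt rI\lesssim1/T$. Finally choose two pairs with $0<|p\wedge p'|\lesssim1$, and take $M=(p\wedge p')S$.
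\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:short}]
Summing trivially over multiples gives $\mathcal S\ll\sum1/(|\fa||\fb|)$. The sum is over the non-resonant pairs with $|\fa|\ll X_1$, $|\fb|\ll X_2$ and $\kappa(\fb)\asymp\kappa$ which satisfy \eqref{eq:window}. Restrict $|\fa|$ and $|\fb|$ to dyadic ranges, the smaller at $A$ and the larger at $A'$. Put $X=AA'$, so that $Y\ll X\ll T/P$. By \eqref{eq:count}, this part of the sum is
\[
\ll\frac{T^\eps}X(1+A^2\kappa)(1+A'^2\omega)\ll T^\eps\Big(\frac1Y+\frac{\kappa A}{A'}+X_1\omega+\frac1P\Big).
\]
Since $X_1\omega=(J\omega)^{1/2}\le T^{-1/5}$, we are done unless $\kappa A/A'\ge K^{-1/2}$.

In that case apply Lemma \ref{lemma:rigid} with $p=v_\fa$, and with $q=\pm v_\fb$ or $q=\pm\sigma v_\fb$. If $\Lambda_2=\Lambda$, the resulting $M$ is scalar by integrality. If $\Lambda_2=\sigma\Lambda$, then $\sigma M$ is a multiple of a resonant matrix. Either way one of our pairs would be resonant. Hence there are $O(X/K)$ pairs, and they contribute $O(1/K)$.
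\end{proof}

\section{Twisted averages along unipotent orbits}\label{section:dynamics}
\subsection{Statement of results}
The notation of this section is independent of the rest of the paper, apart from $\sigma$ and $\wedge$. Write elements of $\mr^4$ as $(p,q)$ with $p,q\in\mr^2$. Let $G\cong Sp_4(\mr)$ be the group of the symplectic form $p\wedge\sigma q'-p'\wedge\sigma q$. Let $\mathcal X\cong Sp_4(\mr)/Sp_4(\mz)$ be the space of lattices that are self-dual for this form. It contains $\Lambda\oplus\sigma\Lambda$ for every unimodular $\Lambda\subset\mr^2$.

Let $\fu$ be the three-dimensional space of $2\times2$ matrices $Z$ for which $p\wedge\sigma Zp'$ is symmetric in $p,p'$. Give it a Euclidean norm with $|I|=1$. Define elements of $G$ by
\[
n(Z)(p,q)=(p,q+Zp),\qquad u_t=n(tI),\qquad a_R(p,q)=(R^{-1/2}p,R^{1/2}q).
\]
Then $a_Rn(Z)a_R^{-1}=n(RZ)$, and $n(\fu)$ is the expanding horospherical subgroup of $a_R$. For a unimodular lattice $L$, let $\alpha(L)\ge1$ be the reciprocal of the least covolume of a nonzero subgroup of $L$. We call $F$ on $\mathcal X$ \emph{$N$-Lipschitz} if $|F|\le1$ and $|F(hL)-F(L)|\le N\|h-1\|$ for $h\in G$.

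\begin{myprop}\label{prop:twisted}
There is an absolute $\delta_0>0$ with the following property. Let $R$ be large and $N=R^{\delta_0}$. If $F$ is $N$-Lipschitz, $\alpha(L)\le N$, and $N^{-1}\le|\xi|\le N$, then
\[
\frac1R\int_0^Re^{i\xi t}F(u_ta_RL)\,dt\ll N^{-1}.
\]
\end{myprop}

We use three standard facts. In each, $N\ge2$ and $\alpha(L)\le N$.
\begin{enumerate}
\item[(F1)] $L$ is not fixed by any $h\ne1$ with $\|h-1\|\le N^{-C}$ \cite[Proposition 3.5]{KM3}. Hence, for $\rho\le N^{-C}$, the set $\{\alpha\le N\}$ splits into $O(\rho^{-10})$ cells, in each of which any two lattices differ by an element $1+O(\rho)$.
\item[(F2)] For $R,N'\ge1$, the set of $s\in[0,1]$ with $\alpha(a_Ru_sL)>N'$ has measure $\ll N^CN'^{-c}$. This is the nondivergence theorem \cite[Theorem 5.2]{KM1}. Its hypothesis holds because $\sup_s\|a_Ru_s\mathbf w\|\gg\|\mathbf w\|$ on each $\bigwedge^j\mr^4$. Indeed, for $\mathbf w\neq0$, the projection of $u_s\mathbf w$ to the weight spaces not contracted by $a_R$ cannot vanish identically.
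\item[(F3)] Correlations of smooth functions under $h\in G$ decay like $\|h\|^{-c}$, times a product of Sobolev norms \cite[Corollary 3.5]{KM2}. By smoothing, an $N$-Lipschitz $F$ satisfies $\int F(u_t\,\cdot)\overline F=|\int F|^2+O(N^C|t|^{-c})$. By thickening as in \cite[\S2]{KM3}, the mean of $F(a_Rn(Z)L)$ over a unit cube in $\fu$ containing $0$ is $\int F+O(N^CR^{-c})$.
\end{enumerate}

Put $F_H(L)=H^{-1}\int_0^He^{i\xi t}F(u_tL)\,dt$. We argue by downward induction on the dimension of a subspace of $\fu$.

\begin{mylemma}\label{lemma:induction}
There are absolute constants $A\ge3$ and $\delta_1,\delta_2,\delta_3>0$ with the following property. Let $k\in\{1,2,3\}$, let $e_1=I,\dots,e_k$ be orthonormal in $\fu$, and let $\mathcal B$ be the unit cube that they span. Let $H$ be large, $R=H^A$ and $N=H^{\delta_k}$. If $F$ is $N$-Lipschitz, $\alpha(L)\le N$, and $N^{-1}\le|\xi|\le N$, then the mean of $|F_H(n(Z)a_RL)|$ over $Z\in R\mathcal B$ is at most $1/N$.
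\end{mylemma}

The case $k=1$ implies Proposition \ref{prop:twisted}, since replacing $F$ by $F_H$ there costs $O(H/R)$. For $k=3$, (F3) gives $\int|F_H|^2\ll N^CH^{-c}$. As $|F_H|^2$ is $O(NH^2)$-Lipschitz, a second use of (F3) proves this case, with $A$ large and $\delta_3$ small.

\subsection{Setting up the inductive step}
Let $k\le2$, and assume the lemma for $k+1$. Let $W$ be the span of $e_1,\dots,e_k$, and write $Z^\perp$ for the component of $Z$ orthogonal to $W$. Let $J$ be a large absolute integer, to be chosen at the end. Put
\[
b=\lfloor H^{1/J}\rfloor,\quad\ell_j=Hb^{j-J},\quad\rho=b^{-12},\quad R_1=b^{1/100},\quad K=R_1^{1/A},\quad N_1=K^{\delta_{k+1}}.
\]
Note that $\ell_j\asymp b^j$ and $N_1\le K$. We choose $\delta_k$ last, so small that $N^{CJ}\le N_1$ for every constant $C$ that occurs. Implied constants may depend on $J$.

Let $N_0=N^C$, with $C$ so large that the measure in (F2) is $O(N^{-3})$ for $N'=N_0$. Let $\chi$ be an $O(1)$-Lipschitz function with values in $[0,1]$, equal to $1$ on $\{\alpha\le N_0\}$ and to $0$ on $\{\alpha\ge2N_0\}$. For $L'\in\mathcal X$, let $\gamma(L')$ be the mean of
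\[
|F_K(n(Z)L')|\,\chi(a_{R_1}^{-1}n(Z)L')\qquad\text{over }Z\in W,\ |Z|\le2b^3 .
\]
Then $\gamma$ is $b^7$-Lipschitz, and
\begin{equation}\label{eq:gammashift}
\gamma(n(Z)L')-\gamma(L')\ll N|Z^\perp|+b^{-3}|Z|\qquad(Z\in\fu).
\end{equation}
The inductive hypothesis says that $\gamma$ is usually small along curves that move away from $W$.

\begin{mylemma}\label{lemma:curve}
Let $D:[-1,1]\to\fu$ be a polynomial of degree at most two with $D(0)=0$, $\max|D|\ll b^2$, and $\max|D^\perp|\ge R_1^{10}$. Then for every $L'\in\mathcal X$,
\[
\int_{-1}^1\gamma(n(D(x))L')\,dx\ll N_1^{-1}.
\]
\end{mylemma}
\begin{proof}
First let $e\perp W$ be a unit vector. The mean of $\gamma(n(xe)L')$ over an interval of length $R_1$ is an average over a region of $W+\mr e$. Cover this region by cubes of side $R_1$. If the factor $\chi$ does not vanish identically on the cube with corner $Z_0$, then $\alpha(a_{R_1}^{-1}n(Z_0)L')\ll N_0$. The case $k+1$ of Lemma \ref{lemma:induction} then applies to that cube, with $K$ in place of $H$. So the mean is $O(1/N_1)$, for every $L'$.

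By \eqref{eq:gammashift} we may replace $D$ by $D^\perp$. Let $B=\max|D^\perp|$. Outside an interval of length $O(1/R_1)$, the speed of $D^\perp$ is at least $B/R_1$. Cut the rest into intervals of length $\asymp R_1^3/B$. On each, $D^\perp$ is within $O(R_1^6/B)=O(R_1^{-4})$ of a linearly parametrized segment of length $\gg R_1^2$. Now apply \eqref{eq:gammashift} and the first paragraph.
\end{proof}

\subsection{A set of typical points}
Suppose that the conclusion of Lemma \ref{lemma:induction} fails for $k$. Write $L_Z=n(Z)a_RL$ and $f(Z)=e^{i\xi t}F(L_Z)$, where $t$ is the $e_1$-coordinate of $Z\in W$.

Consider the box obtained from $R\mathcal B$ by replacing its first side with $[t_0,t_0+H\lceil R/H\rceil]$. Give it the uniform probability measure $\mathbb P$. For $1\le j\le J$, cut it into consecutive segments of length $\ell_j$ parallel to $I$. These partitions are nested. Let $I_j(Z)$ be the segment containing $Z$, and let $f_j(Z)$ be the mean of $f$ on it. For a suitable $t_0\in[0,H]$, the mean of $|f_J|$ is at least $1/(2N)$.

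The maximal segments on which the mean of $f$ is less than $1/(4N)$ in absolute value contribute at most $1/(4N)$ to the mean of $|f_J|$. Hence
\begin{equation}\label{eq:T1}
|f_j(Z)|\ge1/(4N)\qquad(1\le j\le J)
\end{equation}
on a set of measure at least $1/(4N)$, which is a union of segments $I_1$. On each of them, the mean of $e^{i\xi t}F_K(L_Z)$ is $f_1+O(K/b)$. So on a subset of measure $\gg N^{-2}$ we also have $|F_K(L_Z)|\gg1/N$. We now remove from this subset $O(1)$ sets of measure $O(N^{-3})$.

By (F2) we may assume that
\begin{equation}\label{eq:T2}
\alpha(a_r^{-1}L_Z)\le N_0\qquad\text{for }r\in\{1,\ R_1,\ H^2/b\}.
\end{equation}
Next, tile the box by boxes with sides between $b^3/2$ and $b^3$. Discard those in which our set has density less than $N^{-3}$. The remaining points satisfy
\begin{equation}\label{eq:T3}
\gamma(L_Z)\gg N^{-4}.
\end{equation}

Split $\{\alpha\le N_0\}$ into $O(b^{120})$ cells as in (F1), and regard its complement as one more cell. Let $\pi_j(Z)$ be the proportion of $Z'\in I_j(Z)$ for which $L_{Z'}$ lies in the same cell as $L_Z$. Summing over the cells within each segment shows that
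\[
\mathbb P(\pi_J<b^{-121})\ll b^{-1},\qquad\mathbb P(\pi_{j-1}<N^{-3}\pi_j)\le N^{-3}.
\]
We remove these sets as well. The product of the ratios $\pi_{j-1}/\pi_j$ is now at most $b^{121}$, and each ratio is at least $N^{-3}$. Since $N^{3J}\le b$, the number of ratios exceeding $N_1^{1/6}$ is at most a constant $C_1$, \emph{independent of $J$}.

Call $j$ with $16\le j<J$ \emph{regular} if
\begin{equation}\label{eq:regular}
\pi_{j-2}(Z)\le N_1^{1/2}\pi_{j+1}(Z).
\end{equation}
All but $3C_1$ of these $j$ are regular. By the pigeonhole principle we obtain a set $\mathcal T$ with $\mathbb P(\mathcal T)\gg N^{-2}$, on which \eqref{eq:T1}--\eqref{eq:T3} hold and the set of regular $j$ is constant.

Finally, keep the $Z\in\mathcal T$ for which $\mathcal T$ has density at least $N^{-3}$ in every $I_j(Z)$, and then restrict $L_Z$ to the most popular cell. This gives $\mathcal T'\subset\mathcal T$ with $\mathbb P(\mathcal T')\ge b^{-121}$.

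\subsection{Counting orbit segments}
For $Z,Z'\in\mathcal T'$ we have $L_{Z'}=hL_Z$ with a unique $h=1+O(\rho)$. Call $Z$ and $Z'$ \emph{$j$-close} if $\|u_shu_{-s}-1\|\le1$ for $|s|\le\ell_j$. In $2\times2$ blocks,
\begin{equation}\label{eq:conj}
h=\begin{pmatrix}h_1&h_2\\h_3&h_4\end{pmatrix},\qquad
u_shu_{-s}=\begin{pmatrix}h_1-sh_2&h_2\\h_3+s(h_1-h_4)-s^2h_2&h_4+sh_2\end{pmatrix}.
\end{equation}
So $j$-close points have $h_1-h_4\ll\ell_j^{-1}$ and $h_2\ll\ell_j^{-2}$. Let $m_j$ be the least number of classes in a partition of $\mathcal T'$ into sets of pairwise $j$-close points. We give incompatible lower and upper bounds for $m_J$.

\emph{The lower bound.} Let $Z,Z'$ be $J$-close with $|Z-Z'|\le H^2/b^2$, and put $r=H^2/b$. Then $a_r^{-1}n(Z-Z')ha_r=1+O(1/b)$, and this element fixes $a_r^{-1}L_Z$. By \eqref{eq:T2} and (F1) it is trivial, so $|Z-Z'|\le1$. Each class therefore has measure $\ll(b/H)^{2k}$, and
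\begin{equation}\label{eq:lower}
m_J\gg b^{2kJ-125}.
\end{equation}

\emph{The drift.} Cutting into cells of size $b^{-33}$ gives $m_{16}\ll b^{330}$. Now let $16\le j<J$, and put $\ell=\ell_{j+1}$. Fix a class of $j$-close points and a point $Z_0$ in it. For $Z$ in the class and $|s|\le\ell$, the matrix \eqref{eq:conj} attached to $Z_0,Z$ is the product of a block upper triangular element $1+O(\rho)$ of $G$ and $n(\widetilde D)$. Here $\widetilde D\in\fu$ is given by
\[
\widetilde D=(h_4+sh_2)^{-1}\big(h_3+s(h_1-h_4)-s^2h_2\big)=h_4^{-1}\big(s(h_1-h_4)-s^2h_2\big)+O(\rho).
\]
Let $D_Z(s)$ be the orthogonal projection of the last polynomial to $\fu$. Then
\begin{equation}\label{eq:drift}
u_sL_Z=(1+O(\rho))\,n(D_Z(s))\,u_sL_{Z_0}\qquad(|s|\le\ell),
\end{equation}
and the coefficients of $s/\ell$ and $(s/\ell)^2$ in $D_Z$ are $O(b)$ and $O(b^2)$ respectively.

Give polynomials the maximum norm on $[-\ell,\ell]$. If $\|D_Z-D_{Z'}\|\ll1/K$, then $Z$ and $Z'$ are $(j+1)$-close. Covering the possible coefficients shows that $m_{j+1}\le b^{10}m_j$. We claim that
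\begin{equation}\label{eq:branch}
m_{j+1}\le b^{3(k-1)+1/2}m_j\qquad\text{if $j$ is regular.}
\end{equation}
Granting this, $m_J\ll b^{330+30C_1+(3k-5/2)J}$. Since $3k-5/2\le2k-1/2$ for $k\le2$, this contradicts \eqref{eq:lower} when $J$ is large. So it remains to prove \eqref{eq:branch}.

\emph{Drift transverse to $W$.} For $Z$ in the class, put
\[
S_Z=\{s:Z+sI\in\mathcal T\cap I_{j+1}(Z)\}\subset[-\ell,\ell],\qquad\text{so that}\quad|S_Z|\ge N^{-3}\ell .
\]
Suppose that $D=D_{Z'}-D_Z$ satisfies $\|D^\perp\|\ge R_1^{10}$. Choose a lattice $L_{\mathfrak c}$ in each cell $\mathfrak c$. Let $s\in S_Z\cap S_{Z'}$, and let $\mathfrak c$ be the cell of $u_sL_Z$. By \eqref{eq:drift},
\[
u_sL_{Z'}=(1+O(\rho b^4))\,n(D(s))L_{\mathfrak c}.
\]
So $\gamma(n(D(s))L_{\mathfrak c})\gg N^{-4}$ by \eqref{eq:T3}. On the segment $I_{j-2}(Z+sI)$ the polynomial $D$ varies by $O(1/b)$, so this lower bound holds on the whole segment.

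Let $\pi(\mathfrak c)$ be the proportion of $I_{j+1}(Z)$ whose lattices lie in $\mathfrak c$. By \eqref{eq:regular}, the corresponding proportion of $I_{j-2}(Z+sI)$ is at most $N_1^{1/2}\pi(\mathfrak c)$. Sum over the short segments and over the cells, and apply Lemma \ref{lemma:curve}. This gives
\[
|S_Z\cap S_{Z'}|\ll N^4N_1^{1/2}\sum_{\mathfrak c}\pi(\mathfrak c)\int_{-\ell}^\ell\gamma(n(D(s))L_{\mathfrak c})\,ds\ll N^4N_1^{-1/2}\ell .
\]
By Cauchy's inequality, only $O(N^3)$ sets $S_Z$ can have pairwise intersections this small. So the $D_Z^\perp$ lie in $O(N^3)$ balls of radius $R_1^{10}$.

If $k=2$, we cover the $e_2$-components trivially. In either case the class splits into
\begin{equation}\label{eq:subclasses}
\ll N^3(R_1^{10}K)^4(b^3K^2)^{k-1}
\end{equation}
subclasses, in each of which $D_Z=D_*+\varphi_ZI+O(1/K)$. Here $D_*$ is the drift of a fixed member, and $\varphi_Z$ is a real polynomial of degree at most two with $\varphi_Z(0)=0$ and $\|\varphi_Z\|\ll b^2$.

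\emph{Drift along $I$.} Fix a subclass, and put $\Psi(s)=F(n(D_*(s))u_sL_{Z_0})$. Shifting $s$ by $O(b^2)$ changes $D_*$ and $\varphi_Z$ by $O(b^4/\ell)$. So \eqref{eq:drift} gives
\[
F(u_sL_Z)=\Psi(s+\varphi_Z(s))+O(N/K).
\]
Insert this in \eqref{eq:T1} at level $j+1$, and take $s+\varphi_Z(s)$ as the new variable. For some interval $E_Z\subset[-\ell,\ell]$ we obtain
\[
\Big|\int_{E_Z}e^{-i\xi\varphi_Z(s)}\,e^{i\xi s}\Psi(s)\,ds\Big|\gg\ell/N .
\]
If $\|\varphi_Z-\varphi_{Z'}\|\ge K$, then by van der Corput's lemma the integral of $e^{i\xi(\varphi_Z-\varphi_{Z'})}$ over any subinterval of $[-\ell,\ell]$ is $O(\ell(N/K)^{1/2})$. Suppose that $m$ of the $\varphi_Z$ are pairwise separated in this way. Cauchy's inequality gives
\[
m^2N^{-2}\ll m+m^2(N/K)^{1/2},
\]
so $m\ll N^2$. The $\varphi_Z$ are therefore covered by $O(N^2K^4)$ sets of diameter $1/K$. Multiplying by \eqref{eq:subclasses} gives at most $b^{3(k-1)}R_1^{50}$ classes, which is \eqref{eq:branch}. This proves Lemma \ref{lemma:induction} and Proposition \ref{prop:twisted}.

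\section{The bulk range}\label{section:bulk}
\subsection{First steps}
We now prove Proposition \ref{prop:bulk}. Its hypotheses give
\[
\kappa\ge P^{-2},\qquad P^{-3/2}T^{1/2}\ll X_2\le X_1\ll(PT)^{1/2}.
\]
In particular $\Phi^\flat=\Phi$ in the block. By Lemma \ref{lemma:vdC}, any set of pairs of cusps with $|\fa|,|\fb|\le Y$ contributes $O(Y^4T^{-c})$. So we need only exclude the pairs $(\fa,\fa)$ and $(\fa,M\fa)$.

By \eqref{eq:window}, $\mathcal S$ splits into four sums. In each, $p=v_1$ has nearly the same direction as $q$, where $q=\pm v_2$ or $q=\pm\sigma v_2$. The pairs $(\fa,\fa)$ can occur only in the first case, and the pairs $(\fa,M\fa)$ only in the second. Put
\[
x=p/\sqrt T,\qquad d=p\wedge q,\qquad s=s(p,q)=p\cdot q/|p|^2.
\]
The angle from $p$ to $q$ is $\phi=\arctan(d/(Ts|x|^2))$, and $|q|/|p|=s/\cos\phi$. By Lemma \ref{lemma:Omega}, and apart from the excluded pairs, each of the four sums takes the form
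\begin{equation}\label{eq:standard}
\frac1T\sum_{p\in\Lambda,\ q\in\Lambda_2}s^{2iT}\,W(x,d,s),\qquad\Lambda_2\in\{\Lambda,\sigma\Lambda\}.
\end{equation}
Here $W$ is \emph{$P$-admissible}. By this we mean that $W$ and its first derivatives are $O(P^C)$, and that $W$ is supported where $P^{-C}\le|x|,s\le P^C$ and $|d|\le P^C$. We distinguish two cases.

\emph{The generic case.} Here $\Lambda_2=\sigma\Lambda$ and there is no resonant matrix. No pairs are excluded.

\emph{The commensurable case.} Suppose that $\Lambda_2=\sigma\Lambda$ and that $M$ is resonant. Substitute $q=\sigma\sigma_Mq'$, where $q'\in\sigma_M\Lambda\subset\Delta^{-1/2}\Lambda$. Since $\sigma\sigma_M=I+O(Y/T)$, both $T(s-s')$ and $d-d'$ are smooth functions of $(x,d',s')$, bounded with their first derivatives by $Y^C$. So we get a sum \eqref{eq:standard} with $\Lambda_2=\sigma_M\Lambda$ and a $Y$-admissible weight. The excluded pairs are those with $d'=0$, and all others have $|d'|\ge\Delta^{-1/2}\gg1/Y$. We impose the exclusion by a smooth cutoff in $d'$. The case $\Lambda_2=\Lambda$ is the same, with $\Delta=1$ and no substitution. Thus in this case
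\begin{equation}\label{eq:comm}
\Lambda_2\subset\Delta^{-1/2}\Lambda,\qquad W\text{ is $Y$-admissible},\qquad W(x,0,s)=0,
\end{equation}
and again no pairs are excluded.

In both cases put $L_0=\Lambda\oplus\Lambda_2$ and
\[
L(s)=a_Tu_{-s}L_0=\big\{\big(p/\sqrt T,\ \sqrt T(q-sp)\big):(p,q)\in L_0\big\}.
\]
Fix $w_1\in C_c^\infty(\mr)$ with integral $1$. For a lattice $L\subset\mr^4$, define
\[
F_s(L)=\sum_{(p,q)\in L}W(p,p\wedge q,s)\,w_1(t)\,e^{2it/s},\qquad t=p\cdot q/|p|^2 .
\]
The point of $L(s)$ that comes from $(p,q)\in L_0$ has $t=T(s(p,q)-s)$. On the support of $w_1$ we therefore have $s(p,q)^{2iT}=s^{2iT}e^{2it/s}+O(Y^C/T)$. Trivially, there are $O(Y^CT^{3/2})$ relevant points. It follows that \eqref{eq:standard} equals
\begin{equation}\label{eq:orbit}
\int_0^\infty s^{2iT}F_s(L(s))\,ds+O(Y^CT^{-1/2}).
\end{equation}

\subsection{Removing the cusp}
We claim that, for a large enough $C_2$, the $s$ with $\alpha(L(s))\ge Y^{C_2}$ contribute $O(T^{-\delta})$ to $\int|F_s(L(s))|\,ds$.

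In the commensurable case they contribute nothing. Expand $p$ and $q$ in a bounded basis of $\Lambda$. By \eqref{eq:comm}, each point of $L(s)$ then becomes two vectors of the planar lattice
\[
\big\{\big(m/\sqrt T,\ \sqrt T(n/\sqrt\Delta-sm)\big):m,n\in\mz\big\},
\]
and the determinant of these two vectors is $\pm p\wedge q$. This lattice has covolume $\Delta^{-1/2}$. If $F_s(L(s))\ne0$, it has two independent vectors of length at most $Y^C$. Then it has no nonzero vector shorter than $Y^{-C}$. The same follows for $L(s)$, so $\alpha(L(s))\le Y^C$.

In the generic case, Blichfeldt's bound gives $F_s(L)\ll P^C\alpha(L)$. Also $\alpha(L(s))\ll P^CT$. So the claim follows from the next lemma by dyadic summation, because $\beta/\eta$ is small.

\begin{mylemma}\label{lemma:cusp}
In the generic case, for $N\ge Y$, the set of $s\in[P^{-C},P^C]$ with $\alpha(L(s))\ge N$ has measure $\ll P^{O(1)}T^\eps(N^{-2}+N^{-1}Y^{-1/2})$.
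\end{mylemma}
\begin{proof}
Write $\lesssim$ for inequalities up to a factor $P^{O(1)}T^\eps$. The lattice $L(s)$ has a subgroup of covolume at most $1/N$, whose rank is $1$, $2$ or $3$.

In rank one, there is $0\ne(p,q)\in L_0$ with $|p|\le\sqrt T/N$ and $|q-sp|\le1/(N\sqrt T)$. Then $p,q\ne0$, $|q|\lesssim|p|$, and $|p\wedge q|\le1$. By \eqref{eq:count}, there are $O(A_1A_2)$ pairs of primitive vectors of sizes $A_1,A_2$ with determinant at most $1$ in absolute value. Allowing for multiples, there are $\lesssim D^2$ pairs $(p,q)$ with $|p|\asymp D$. Each accounts for a set of $s$ of measure $O(1/(ND\sqrt T))$. Summing over dyadic $D\le\sqrt T/N$ gives $\lesssim N^{-2}$.

Rank three is the case of rank one for the dual lattice. This consists of the points $(\sqrt T(p+sq),q/\sqrt T)$ with $(p,q)\in L_0^*$, so the same argument applies.

In rank two, let the subgroup come from $(p,q),(p',q')\in L_0$. Put
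\[
d_1=p\wedge p',\qquad d_2=q\wedge q',\qquad Sv=(v\wedge p')q-(v\wedge p)q'.
\]
Then $d_1,d_2\in\mz$, $S\in\Hom(\Lambda,\sigma\Lambda)$, and $\det S=d_1d_2$. Computing Pl\"ucker coordinates in $L(s)$, we find
\[
d_1\ll T/N,\qquad S-sd_1I\ll1/N,\qquad d_2-s\tr S+s^2d_1\ll1/(NT).
\]
If $d_1=0$, then $S=0$ and $d_2=0$, which is impossible. So $d_1\ne0$, and the middle condition gives $\det S\ne0$. Hence $S$ determines $(d_1,d_2)$ in $O(T^\eps)$ ways. For $|d_1|\asymp D$, the last condition confines $s$ to a set of measure $O((NTD)^{-1/2})$.

The matrix $S$ lies in a cylinder about $\mr I$, of length $\lesssim D$ and radius $O(1/N)$. If the lattice points in this cylinder are not collinear, there are $\lesssim D/N$ of them by Blichfeldt's bound. Since $D\ll T/N$, the total measure is then $\lesssim N^{-2}$.

Otherwise they are multiples of one primitive $S_0$, and $\sigma S_0$ is not resonant. So $\|S_0\|>Y$ or $\dist(S_0,\mr I)>Y/T$. In the first case there are $\lesssim D/Y$ nonzero multiples. In the second there are $\lesssim\min(D,T/(NY))\le(DT/(NY))^{1/2}$. In both cases the total measure is $\lesssim N^{-1}Y^{-1/2}$.
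\end{proof}

\subsection{Proof of Proposition \ref{prop:bulk}}
By the claim, we may replace $F_s$ in \eqref{eq:orbit} by $\widetilde F_s=F_s\cdot U(\alpha/Y^{C_2})$. This function is bounded by $Y^C$, and is Lipschitz in both $L$ and $s$ with constant $Y^C$.

In every case $\Lambda_2=\tau\Lambda$ for a bounded $\tau$ of trace $0$ and determinant $-1$. (For $\Lambda_2=\Lambda$, take $\tau=\mathrm{diag}(1,-1)$ in a bounded basis of $\Lambda$.) A bounded element of $SL_2(\mr)$ conjugates $\tau$ to $\sigma$. Applied to both $p$ and $q$, it commutes with $u_t$ and $a_R$, and carries $L_0$ into $\mathcal X$. So the results of Section \ref{section:dynamics} apply.

Let $R=T^{1/3}$. Replace $s$ by $s-t/T$ and average over $0\le t\le R$. Since $L(s-t/T)=u_tL(s)$, the integral becomes
\[
\int s^{2iT}\,\frac1R\int_0^Re^{-2it/s}\,\widetilde F_s\big(u_ta_R\,a_{T/R}u_{-s}L_0\big)\,dt\,ds+O(Y^CT^{-1/3}),
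\]
where $Y^{-C}\le s\le Y^C$. By (F2), we have $\alpha(a_{T/R}u_{-s}L_0)\le R^{\delta_0}$ outside a set of $s$ of measure $O(Y^CT^{-c})$. For the other $s$ we apply Proposition \ref{prop:twisted} to $Y^{-C}\widetilde F_s$, with $\xi=-2/s$. The total is $O(Y^CT^{-c})$ with absolute $C$ and $c$, which is a power saving when $\eta$ is small. This proves Proposition \ref{prop:bulk}, and completes the proof of Theorem \ref{thm:main}.

\section{Corollaries \ref{coro:vertical} and \ref{coro:generic}}
\subsection{Vertical geodesics}
In the coordinates $(c,d)$ on $\Lambda$, the map $\sigma$ is $(c,d)\mapsto(c,-2xc-d)$. By integrality, a resonant matrix is, up to sign,
\[
(c,d)\mapsto(q'c,-a'c-q'd),\qquad(a',q')=1,\quad1\le q'\ll Y,\quad|2xq'-a'|\ll Y/T .
\]
Then $|aq'-a'q|\ll Y/Q+QY/T=o(1)$, so $a'/q'=a/q$. Hence $\Delta=q^2$, $z^*=a/q-\overline z$, and $d(z,z^*)=|\vartheta|/y+O(|\vartheta|^3)$.

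If there is no resonant matrix, then $q(1+|\vartheta|T)\gg Y$. Since $b_{q^2}(T)\ll q^{-1+\eps}$, we then have $b_{q^2}(T)J_0(\vartheta T/y)\ll Y^{-1/2}$, and we may insert this term freely.

It remains to check that $b_{q^2}(T)=B_q(1,T)$. In \cite{Y2}, $B_q(1,T)$ is defined as the multiplicative function of $q$ with
\begin{equation}\label{eq:Bq}
B_{p^m}(1,T)=\Big(\sum_{j\ge m}\frac{\tau_{iT}(p^j)^2}{p^j}-\frac{\tau_{iT}(p^{m-1})^2}{(p-1)p^{m-1}}\Big)\Big/\sum_{j\ge0}\frac{\tau_{iT}(p^j)^2}{p^j}.
\end{equation}
Use $\tau_{iT}(p^j)=\sin((j+1)T\log p)/\sin(T\log p)$ and sum the geometric series. After multiplication by $(p-1)p^{-2}|p-p^{2iT}|^2$, the numerator becomes $p^{-m}(p\,\tau_{iT}(p^{2m})-\tau_{iT}(p^{2m-2}))$ and the denominator becomes $p+1$. This agrees with \eqref{eq:b}, and proves Corollary \ref{coro:vertical}.

\subsection{Diophantine geodesics}
Take $\eta$ small in terms of $A$. A resonant $M$ would move some cusp $\fa$ with $|\fa|\ll1$, and then $|v_{M\fa}\wedge\sigma v_\fa|\ll Y/T$ would contradict the hypothesis. The pairs $\fa\ne\fb$ with $|\fa|,|\fb|\le Y$ are negligible, as in Section \ref{section:C}. So $\mathcal Z_0=\langle k\rangle$ up to a negligible error.

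By \eqref{eq:convex}, only the cusps with $\kappa\le T^{-1/4}$ matter in the second term of \eqref{eq:C}. If there were two of them, $\fa$ and $\fb$, they would lie near different axes. The cusps of $v_\fa+v_\fb$ and $v_\fa-v_\fb$ would then violate the hypothesis. If there is one, then $\langle y_\fa^{1+2iT}\rangle$ is negligible by integration by parts. This proves the asymptotic in Corollary \ref{coro:generic}.

The hypothesis holds for almost all $g$ by the Borel--Cantelli lemma. For the vertical geodesic above $x$ we have $|v_\fa\wedge\sigma v_\fb|=|cd'+c'd+2xcc'|$, which gives the last assertion.

\begin{thebibliography}{GMSY}
\bibitem[Bl]{Bl} V. Blomer, \emph{Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[DZ]{DZ} S. Dyatlov and M. Zworski, \emph{Quantum ergodicity for restrictions to hypersurfaces}, Nonlinearity 26 (2013).
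\bibitem[EMV]{EMV} M. Einsiedler, G. Margulis, and A. Venkatesh, \emph{Effective equidistribution for closed orbits of semisimple groups on homogeneous spaces}, Invent. Math. 177 (2009).
\bibitem[EMM]{EMM} A. Eskin, G. Margulis, and S. Mozes, \emph{Quadratic forms of signature $(2,2)$ and eigenvalue spacings on rectangular $2$-tori}, Ann. of Math. 161 (2005).
\bibitem[GMSY]{GMSY} I. Gekhtman, S. Machado, O. Solan, and Y. Yifrach, \emph{The structure of almost stationary measures}, arXiv:2608.01466.
\bibitem[GRS]{GRS} A. Ghosh, A. Reznikov, and P. Sarnak, \emph{Nodal domains of Maass forms I}, Geom. Funct. Anal. 23 (2013).
\bibitem[Hu]{Hu} P. Humphries, \emph{Restricted arithmetic quantum unique ergodicity}, lecture slides, 2023 and 2024.
\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem[KM1]{KM1} D. Kleinbock and G. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds}, Ann. of Math. 148 (1998).
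\bibitem[KM2]{KM2} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).
\bibitem[KM3]{KM3} D. Kleinbock and G. Margulis, \emph{On effective equidistribution of expanding translates of certain orbits in the space of lattices}, arXiv:math/0702433.
\bibitem[Li]{Lin} Z. Lin, \emph{Polynomially effective equidistribution for certain unipotent subgroups in quotients of perfect Lie groups}, arXiv:2511.15696.
\bibitem[LMW]{LMW} E. Lindenstrauss, A. Mohammadi, and Z. Wang, \emph{Effective equidistribution for some one parameter unipotent flows}, arXiv:2211.11099.
\bibitem[LMY]{LMY} E. Lindenstrauss, A. Mohammadi, and L. Yang, \emph{Polynomially effective equidistribution for unipotent orbits in products of $\mathrm{SL}_2$ factors}, arXiv:2601.09983.
\bibitem[LS]{LS} W. Luo and P. Sarnak, \emph{Quantum ergodicity of eigenfunctions on $PSL_2(\mz)\backslash\mathbb H^2$}, Publ. Math. IH\'ES 81 (1995).
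\bibitem[MT]{MT} G. Margulis and G. Tomanov, \emph{Invariant measures for actions of unipotent groups over local fields on homogeneous spaces}, Invent. Math. 116 (1994).
\bibitem[Ra]{Ra} M. Ratner, \emph{On measure rigidity of unipotent subgroups of semisimple groups}, Acta Math. 165 (1990).
\bibitem[SZ]{SZ} Q. Sun and Q. Zhang, \emph{Restricted quantum unique ergodicity under generalized Lindel\"of conjecture}, arXiv:2611.10676.
\bibitem[Ta]{Tao} T. Tao, \emph{The logarithmically averaged Chowla and Elliott conjectures for two-point correlations}, Forum Math. Pi 4 (2016).
\bibitem[Ti]{Ti} E. C. Titchmarsh, \emph{The theory of the Riemann zeta-function}, 2nd ed., Oxford Univ. Press, 1986.
\bibitem[TZ]{TZ} J. Toth and S. Zelditch, \emph{Quantum ergodic restriction theorems: manifolds without boundary}, Geom. Funct. Anal. 23 (2013).
\bibitem[Ve]{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
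\bibitem[Y1]{Y1} M. P. Young, \emph{The quantum unique ergodicity conjecture for thin sets}, Adv. Math. 286 (2016).
\bibitem[Y2]{Y2} M. P. Young, \emph{Equidistribution of Eisenstein series on geodesic segments}, Adv. Math. 340 (2018); arXiv:1711.03944.
\end{thebibliography}

\end{document}
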